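# Numerical vanishing theorems for tame harmonic bundles on compact Kähler manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deng and Hao proved a vanishing theorem for tame harmonic bundles with nilpotent residues, twisted by a semipositive line bundle whose curvature has rank at least $n-k$ everywhere. We remove the nilpotency assumption, allow arbitrary real parabolic levels, and replace the curvature hypothesis by a condition on the intersection numbers of a nef class. For the strict prolongation we obtain a sharp bound, given by a numerical defect of semismallness. A special case is the Kawamata–Viehweg vanishing $H^q(X,K_X\otimes L)=0$, $q>n-\nu(L)$, for every nef line bundle on a compact Kähler manifold, as predicted by Demailly and Peternell.

## 1. Introduction

Let $(X,\omega)$ be a connected compact Kähler manifold of dimension $n$. Let $D=\sum D_j$ be a simple normal crossing (snc) divisor, possibly zero, and let $(E,\theta,h)$ be a tame harmonic bundle on $U=X\setminus D$.

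Let $A=\sum a_jD_j$ be a real divisor, and let $z_j$ be local equations of the $D_j$. We use two extensions of $E$ to $X$:

- $E_A$ consists of the sections with $|s|_h=O(\prod|z_j|^{-a_j-\varepsilon})$ locally, for every $\varepsilon>0$.
- $E_{<A}$ consists of the sections with $|s|_h=O(\prod|z_j|^{-a_j+\varepsilon})$ locally, for some $\varepsilon>0$.

Thus $E_0$ is the bundle ${}^\diamond E$ of [DH]. For the trivial harmonic bundle, $E_A=\mathcal O(\lfloor A\rfloor)$ and $E_{<A}=\mathcal O(\lceil A\rceil-D)$. Either extension $\mathcal E$ gives a complex of vector bundles in degrees $0,\dots,n$,
$$\operatorname{Dol}(\mathcal E)=\big(\Omega_X^\bullet(\log D)\otimes\mathcal E,\ \theta\big).$$

### Previous results

Deng and Hao [DH] proved that $\mathbb H^i(X,\operatorname{Dol}(E_0)\otimes L)=0$ for $i>n+k$ under two assumptions:

- $\theta$ has nilpotent residues.
- $L=L_1\otimes N$, where $N$ is nef and $L_1$ has a smooth semipositive metric with at least $n-k$ positive curvature eigenvalues at every point.

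This extends results of Girbau [Gi], Huang–Liu–Wan–Yang [HLWY] and Arapura [Ar]. On projective manifolds, arbitrary residues are treated by Arapura–Hao–Li [AHL], and versions with boundary twists are in [We] and [KV22]. These results rest on an ample class. Wei [We] notes that his method also covers Sommese's $k$-ample bundles [So], which are semiample by definition.

For bundles that are only nef, less is known, even when $E$ is trivial and $D=0$. Esnault–Viehweg [EV] proved Nakano vanishing for semiample bundles defining a semismall map. On projective manifolds, Wu [Wu] treats nef bundles with a loss of $\dim\mathbf B_+(L)$ in the degree.

On compact Kähler manifolds, Demailly and Peternell [DPe] predicted that $H^q(X,K_X\otimes L)=0$ for $L$ nef and $q>n-\nu(L)$. They proved this for $q\ge n-1$. The theorem of Cao [Ca] and Guan–Zhou [GZ], recently generalized in [V26], involves a multiplier ideal and the numerical dimension of a singular metric, which can be smaller than $\nu(L)$. To my knowledge, the prediction of [DPe] had remained open.

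### New results

A *subvariety* is an irreducible closed analytic subset, possibly $X$ itself. For a nef class $\alpha\in H^{1,1}(X,\mathbb R)$ and a subvariety $Z$, put
$$\nu(\alpha|_Z)=\max\Big\{j:\int_Z\alpha^j\wedge\omega^{\dim Z-j}>0\Big\},\qquad \nu(\alpha)=\nu(\alpha|_X).$$
Define
$$k(\alpha)=\max_{Z}\big(\dim Z-\nu(\alpha|_Z)\big),\qquad d(\alpha,D)=\max_{Z\not\subset D}\big(2\dim Z-\nu(\alpha|_Z)\big).$$
Then $n\le d(\alpha,D)\le n+k(\alpha)$.

**Theorem 1.** *Let $(E,\theta,h)$ be any tame harmonic bundle on $X\setminus D$. Let $L$ be a line bundle and $A$ a real divisor supported on $D$, such that $\alpha=c_1(L)+[A]$ is nef. Then:*

*(i) $\mathbb H^i(X,\operatorname{Dol}(E_A)\otimes L)=0$ for $i>n+k(\alpha)$.*

*(ii) $\mathbb H^i(X,\operatorname{Dol}(E_{<A})\otimes L)=0$ for $i>d(\alpha,D)$.*

The invariant $k(\alpha)$ has the following metric meaning.

**Theorem 2.** *For a nef class $\alpha$ and an integer $k\geq0$, the following are equivalent.*

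1. *$k(\alpha)\le k$.*
2. *For every $c>k$, there are $t>0$ and a Kähler form $\eta\in t\alpha+[\omega]$ with $\operatorname{tr}_\eta\omega<c$.*
3. *The class $\alpha$ contains a smooth form with at least $n-k$ positive eigenvalues at every point. The other eigenvalues may be negative.*

**Corollary 3.** *Let $\alpha=c_1(L)+[A]$ be nef. If $p+q>2\dim Z-\nu(\alpha|_Z)$ for all subvarieties $Z\not\subset D$ with $\dim Z\ge\max(p,q)$, then*
$$H^q\big(X,\Omega^p_X(\log D)(\lceil A\rceil-D)\otimes L\big)=0.$$
*In particular,*
$$H^q\big(X,K_X\otimes L\otimes\mathcal O(\lceil A\rceil)\big)=0\qquad\text{for }q>n-\nu(\alpha).$$

If $L=L_1\otimes N$ is as in [DH] and $p=\dim Z>k$, then
$$\int_Zc_1(L)^{p-k}\wedge\omega^k\ge\int_Zc_1(L_1)^{p-k}\wedge\omega^k>0.$$
So Theorem 1(i) with $A=0$ contains the Deng–Hao theorem, without nilpotency. By Theorem 2, semipositivity of $L_1$ can also be weakened to nefness. Section 8 shows that the numerical hypothesis is strictly weaker and that both bounds are sharp.

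### Method

We use a recent result of J. Liu [Li] on the $J$-equation, which provides singular Kähler metrics satisfying a trace bound. Since it is a preprint, Section 3 proves the statement we need.

As in Girbau's argument, the trace bound gives a Bochner inequality. We replace the $L^2$ resolution of [DH] by an $L^1$ estimate, which shows that $L^2$ solutions extend across $D$ as currents. This estimate needs no bound on $\theta$ and no pointwise upper bound on the Kähler metric. It proves (ii) on a suitable modification of $X$. We then descend along the blow-ups by induction on dimension.

## 2. Conventions

We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$. For $\eta>0$, the trace $\operatorname{tr}_\eta\omega=n\,\eta^{n-1}\wedge\omega/\eta^n$ is convex and decreasing in $\eta$. It does not increase when both forms are restricted to a subspace. The bound $\operatorname{tr}_\eta\omega\le c$ implies $\eta\ge\omega/c$.

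We write $\widetilde\max$ for the regularized maximum [De1, I.5.18]. At each point, $dd^c\widetilde\max(u_j)$ dominates a convex combination of the $dd^cu_j$. Hence $\widetilde\max$ preserves positivity and trace bounds.

For $\alpha$ nef and $p=\dim Z\ge1$, comparing the coefficients of $t^{\nu(\alpha|_Z)}$ gives
$$\lim_{t\to\infty}\frac{p\int_Z(t\alpha+\omega)^{p-1}\wedge\omega}{\int_Z(t\alpha+\omega)^p}=p-\nu(\alpha|_Z).\tag{1}$$

We also use a standard fact about a composition $\mu:X'\to X$ of blow-ups with smooth centres. There is a Kähler form $\omega'$ on $X'$ such that, off the exceptional divisors $\{s_j=0\}$,
$$\omega'=\mu^*\omega+dd^c\psi,\qquad \psi=\sum b_j\log|s_j|^2+(\text{smooth}),\quad b_j>0.\tag{2}$$
Since positivity is open, finitely many other divisors may be included in the sum.

## 3. Singular metrics with bounded trace

The next proposition is due to Liu [Li, Theorems 1.1 and 1.3]. The proof follows his two steps: a duality argument of Lamari type [La], and Demailly's Bergman regularization [De2].

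**Proposition 4.** *Let $\beta,\omega$ be Kähler forms on $X$, with $n\geq1$, and let*
$$c>c_0:=n\int\beta^{n-1}\wedge\omega\Big/\int\beta^n.$$
*There are a proper analytic subset $Y$ and a function $u\in C^\infty(X\setminus Y)$ such that $\eta=\beta+dd^cu>0$ and $\operatorname{tr}_\eta\omega<c$ on $X\setminus Y$. Locally on $X$,*
$$\tfrac1m\log\sum|f_l|^2-C\le u\le C,$$
*where $m>0$ and the $f_l$ are finitely many holomorphic functions with common zero set $Y$.*

*Proof.* **Step 1: a current.** For a semipositive $(n-1,n-1)$-form $G$, define pointwise
$$Q_\omega(G)=\inf\{S\wedge G:\ S>0,\ \operatorname{tr}_S\omega\le1\}.$$
This is concave and homogeneous in $G$, and increasing in $G$ and in $\omega$. Represent forms by Hermitian matrices in an $\omega$-unitary frame, so that $S\wedge G=\operatorname{tr}(SG)\,\omega^n$. Cauchy–Schwarz gives $Q_\omega(G)=(\operatorname{tr}G^{1/2})^2\omega^n$.

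Suppose that $G$ is smooth, positive definite and $dd^c$-closed. By Yau's theorem [Ya], there is a Kähler form $\gamma\in[\beta]$ with $\lambda\gamma^n=Q_\omega(G)$ for a constant $\lambda>0$. Put $\tau=\operatorname{tr}_\gamma\omega$. Since $\int\tau\gamma^n=c_0\int\gamma^n$,
$$\int\beta\wedge G=\int\gamma\wedge G\ge\lambda\int\frac{\gamma^n}{\tau}\ge\lambda\frac{(\int\gamma^n)^2}{\int\tau\gamma^n}=\frac1{c_0}\int Q_\omega(G).$$
So the open convex set $\{(G,s):G>0,\ s<c_0^{-1}\int Q_\omega(G)\}$ misses the linear space $\{(G,\int\beta\wedge G):dd^cG=0\}$.

By Hahn–Banach, some continuous functional $\ell(G)-bs$ is positive on the first set and zero on the second. Letting $s\to-\infty$ shows $b\ge0$, and taking $G=\omega^{n-1}$ shows $b\ne0$. The current $T=\ell/b$ therefore satisfies
$$\int T\wedge G\ge c_0^{-1}\int Q_\omega(G)\qquad\text{for all smooth }G\ge0.\tag{3}$$
The $(n-1,n-1)$-part of a closed form is $dd^c$-closed. Hence $T-\beta$ annihilates closed forms and is exact. Thus $T=\beta+dd^c\varphi$ with $\varphi$ quasi-plurisubharmonic.

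**Step 2: local mollification.** Fix $\sigma>0$ with $(1+\sigma)^2c_0<c$. Choose finitely many coordinate balls $V_j''\Subset V_j'\Subset V_j$, with the $V''_j$ covering $X$, such that near $\overline V_j$
$$\omega_j:=dd^c|z|^2\le\omega\le(1+\sigma)\omega_j,\qquad \beta=dd^cg_j.$$
Put $\varphi_j=\varphi+g_j$. Its mollifications $\varphi_{j,r}=\varphi_j*\varrho_r$ decrease to $\varphi_j$ as $r\to0$.

Apply (3) to $G=\varrho_r(x-\cdot)G_0$ with $G_0>0$ constant, and use $Q_\omega\ge Q_{\omega_j}$. The matrix $S$ of $dd^c\varphi_{j,r}(x)$ with respect to $\omega_j$ then satisfies
$$\operatorname{tr}(SG_0)\ge c_0^{-1}(\operatorname{tr}G_0^{1/2})^2\ge c_0^{-1}\operatorname{tr}G_0.$$
So $S>0$, and the choice $G_0=S^{-2}$ gives
$$\operatorname{tr}_{dd^c\varphi_{j,r}}\omega_j\le c_0\quad\text{on }V_j.\tag{4}$$

**Step 3: Bergman kernels.** Let $\mathcal H_j$ be the space of holomorphic functions on $V_j$ with $\|f\|^2=\int|f|^2e^{-m\varphi_j}<\infty$. It is nonzero by the Hörmander–Bombieri theorem. Put
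$$K_j(x)=\sup_{\|f\|=1}|f(x)|^2,\qquad w_j=\tfrac1m\log K_j-g_j.$$
For any orthonormal basis $(f_l)$ we have $K_j=\sum|f_l|^2$.

Suppose $K_j(x)>0$. Translate the coordinates so that $x=0$, and let $f$ attain the supremum. Then $f$ is orthogonal to the functions vanishing at $x$. For $g\in\mathcal H_j$ it follows that $\langle g,\bar z_if\rangle=\langle z_ig,f\rangle=0$. Hence $\bar z_if$ is the minimal solution of $\bar\partial v=f\,d\bar z_i$.

By (4), Hörmander's estimate gives solutions $v_{i,r}$ of these equations with $\sum_i\int|v_{i,r}|^2e^{-m\varphi_{j,r}}\le c_0/m$. Taking weak limits as $r\to0$ and using minimality, we get
$$\sum_i\|z_if\|^2\le c_0/m.$$
The Levi form of $\log K_j$ at $x$ is
$$\Theta(\xi)=\sup_{g(x)=0,\ g\neq0}\frac{|dg_x(\xi)|^2}{K_j(x)\|g\|^2}.$$
Taking $g=z_if$ gives $|\xi_i|^2\le\|z_if\|^2\,\Theta(\xi)$. So $\Theta>0$ and $\operatorname{tr}\Theta^{-1}\le c_0/m$. Consequently, where $K_j>0$,
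$$\beta+dd^cw_j>0,\qquad \operatorname{tr}_{\beta+dd^cw_j}\omega\le(1+\sigma)c_0.\tag{5}$$

**Step 4: gluing.** We claim that $w_l\ge w_j-C/m$ on $\overline{V_j'}\cap\overline{V_l'}$, with $C$ independent of $m$.

Let $x$ lie in this set, and let $f$ be extremal for $K_j(x)$. On a ball of fixed radius around $x$ inside $V_j\cap V_l$, write $g_l-g_j=2\operatorname{Re}H$ with $H$ holomorphic. Then $|fe^{mH}|^2e^{-m\varphi_l}=|f|^2e^{-m\varphi_j}$. Let $\zeta$ be a cutoff supported in this ball and equal to $1$ on the ball of half the radius. Solve $\bar\partial v=fe^{mH}\bar\partial\zeta$ on $V_l$ with the weight $m\varphi_l+n\log|z-x|^2+|z|^2$. Then $v(x)=0$, and $\zeta fe^{mH}-v\in\mathcal H_l$ has norm bounded independently of $m$ and $x$. Evaluating at $x$ proves the claim.

In particular, the zero sets of the $K_j|_{V'_j}$ patch to a proper analytic set $Y$. Choose $\tau_j\in C^\infty(X)$ equal to $0$ on $V_j''$ and to $-1$ near $\partial V_j'$. Choose $\varepsilon>0$ with $\varepsilon\,dd^c\tau_j\ge-\sigma\beta$, and then $m$ with $C/m<\varepsilon/4$. Using regularization parameter $\varepsilon/4$, set
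$$u(x)=(1+\sigma)^{-1}\,\widetilde\max\{w_j(x)+\varepsilon\tau_j(x):\ x\in V_j'\}.$$
The $j$-th entry does not contribute near $\partial V_j'$, so $u$ is smooth off $Y$. By (5), $\eta=\beta+dd^cu$ is positive and $\operatorname{tr}_\eta\omega\le(1+\sigma)^2c_0<c$. The bounds on $u$ hold because $Y$ is locally defined by finitely many members of an orthonormal basis. ∎

## 4. Proof of Theorem 2

### (1) implies (2)

We glue along strata as in Demailly–Păun [DPa]. Related criteria for a fixed Kähler class are due to G. Chen [Ch] and Song [Sg]. Here we must find one $t$ that works for all subvarieties at once.

Fix $c>k$ and a smooth form $\alpha_0\in\alpha$. Call a smooth function $v$ on a locally closed submanifold $M\subset X$ *$t$-good* if
$$\eta=(t\alpha_0+\omega)|_M+dd^cv>0\quad\text{and}\quad\sup_M\operatorname{tr}_\eta(\omega|_M)<c.$$
Since $\eta\ge\omega/c$, these inequalities survive adding to $\eta$ a form $\ge-\delta\omega$, for small $\delta$. This has two consequences.

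- If $t'\ge t$, then $v+w$ is $t'$-good for some $w\in C^\infty(X)$, because $(t'-t)\alpha$ is nef.
- We may add to $v$ a small positive multiple of a quasi-plurisubharmonic function on $X$ that is smooth near $M$.

**Claim.** *Every subvariety $Z$ of positive dimension has an analytic subset $Y$, with $Z_{\rm sing}\subset Y\subsetneq Z$, such that for some $t$ there is a $t$-good function on $Z\setminus Y$ that is bounded above.*

Take an embedded resolution $\pi:\widetilde Z\to Z$, and restrict $\omega'$ and $\psi$ from (2) to $\widetilde Z$. For $0<s<1$, put $\omega_s=\pi^*\omega+s\omega'$. By nefness there is a Kähler form
$$\beta_s=t\pi^*\alpha_0+(1-s)\pi^*\omega+s\omega'+dd^cw.$$
By formula (1), the constant $c_0$ of the pair $(\beta_s,\omega_s)$ is less than $c$ if we choose $t$ large and then $s$ small. Apply Proposition 4 with a constant between $c_0$ and $c$, obtaining $u$. On a dense Zariski open set,
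$$\beta_s+dd^cu=\pi^*(t\alpha_0+\omega)+dd^c(s\psi+w+u).$$
Since $\pi^*\omega\le\omega_s$, the function $s\psi+w+u$ proves the claim.

We now show, by induction on dimension, that every closed analytic set $Z\subset X$ has a neighbourhood carrying a $t$-good function for some $t$. The case $Z=X$ is statement (2). Near finitely many points, $R|z|^2$ works for large $R$.

Let $\dim Z>0$. The claim gives an analytic set $Y\subset Z$ of smaller dimension, with $Z\setminus Y$ smooth, and a good function $u$ on $Z\setminus Y$ that is bounded above. Adding a small multiple of a quasi-plurisubharmonic function with poles along $Y$ [DPa, Lemma 2.1], we may assume that $u\to-\infty$ along $Y$. By induction, there is a good function $v$ on a neighbourhood $W$ of $Y$. We may take the same $t$ for both.

Choose an open set $W'$ with $Y\subset W'\Subset W$. Subtract a large constant from $v$, so that $\widetilde\max(u,v)=u$ near $Z\cap\partial W'$. Let $w$ be $\widetilde\max(u,v)$ on $Z\cap W'$ and $u$ on $Z\setminus W'$. It is $t$-good on $Z\setminus Y$ and equals $v$ near $Y$. Extend it to a smooth function on $X$ that equals $v$ on a neighbourhood $W''$ of $Y$.

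Let $P=\sum_i\zeta_i\sum_l|g_{il}|^2$, where $(\zeta_i)$ is a partition of unity and the $g_{il}$ locally generate the ideal of $Z$. At points of $Z$ we have $dd^cP\ge0$, with kernel $TZ$ at smooth points. Put
$$\eta_R=t\alpha_0+\omega+dd^c(w+RP).$$
On $Z\cap W''$ this form satisfies the required inequalities for all $R\ge0$. On the compact set $Z\setminus W''$ it is positive definite for large $R$. By block inversion, $\operatorname{tr}_{\eta_R}\omega$ converges uniformly there to the trace computed on $TZ$. For large $R$, the inequalities therefore hold at every point of $Z$, and hence on a neighbourhood.

### (2) implies (3)

Take $c=k+1$. At most $k$ eigenvalues of $\omega$ with respect to $\eta$ are $\ge1$. So $(\eta-\omega)/t\in\alpha$ has at least $n-k$ positive eigenvalues.

### (3) implies (1)

Let $p=\dim Z>k$. For any smooth form $\vartheta\in[\omega]$ we have the Morse-type inequality
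$$\int_Z\omega^p\le\int_{Z^+}\vartheta^p,\qquad Z^+=\{x\in Z_{\rm reg}:\vartheta|_{T_xZ}>0\}.\tag{6}$$
To see this, put $\vartheta_s=\pi^*\vartheta+s\omega'$ on a resolution of $Z$. Let $dV$ be any smooth volume form exceeding the continuous form $\mathbf 1_{\{\vartheta_s>0\}}\vartheta_s^p$. By Yau's theorem there is a Kähler form $\vartheta_s+dd^cw$ with top power $\lambda\,dV$. At a maximum of $w$ we have $\vartheta_s\ge\vartheta_s+dd^cw>0$, so $\lambda<1$. Thus $\int\vartheta_s^p\le\int dV$. Taking the infimum over $dV$ and letting $s\to0$ gives (6).

Let $\gamma\in\alpha$ be as in statement (3). After rescaling $\omega$, it has at least $n-k$ eigenvalues $\ge2$ everywhere. For $0<\varepsilon<1$, choose $\varphi$ with $\eta=\gamma+\varepsilon\omega+dd^c\varphi>0$, and put $\vartheta=\omega+dd^c\varphi$.

On $Z^+$ we have $\eta\ge\gamma-\omega$, so $\eta|_Z$ has at least $p-k$ eigenvalues $\ge1$. We also have $\vartheta\le\eta+C\omega$. Hence $\vartheta^p\le C'\eta^{p-k}\wedge(\eta+\omega)^k$ on $Z^+$, with $C'$ independent of $\varepsilon$. Using (6) and letting $\varepsilon\to0$, we find
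$$\int_Z\alpha^{p-k}\wedge(\alpha+\omega)^k>0.$$
Therefore $\nu(\alpha|_Z)\ge p-k$. ∎

## 5. From $L^2$ estimates to hypercohomology

Let $s_j$ be the canonical section of $\mathcal O(D_j)$, with a smooth norm $|s_j|<1/e$, and put $\rho=\prod|s_j|$.

A *Poincaré metric* is a Kähler metric on $U$ that is locally quasi-isometric to the product of cusp metrics in the variables defining $D$ and Euclidean metrics in the others. It is complete and has finite volume. For any Kähler form $\omega'$ on $X$ and small $\delta>0$, the form $\omega'-\delta\,dd^c\sum\log(-\log|s_j|^2)$ is a Poincaré metric.

We use two known results on harmonic bundles. Neither assumes nilpotency.

**(SM) Prolongation** (Simpson, Mochizuki). Near each point of $X$, there are a holomorphic frame $(e_l)$ of $E$ off $D$ and real divisors $B_l=\sum b_{lj}D_j$ with the following property. The Gram matrix of the sections $e_l\prod|z_j|^{b_{lj}}$ and its inverse are $O(\rho^{-\delta})$ for every $\delta>0$. Consequently
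$$E_A=\bigoplus\mathcal O(\lfloor A-B_l\rfloor)e_l,\qquad E_{<A}=\bigoplus\mathcal O(\lceil A-B_l\rceil-D)e_l.\tag{7}$$
Moreover, $\theta$ has logarithmic poles on each of these bundles. See [Mo1, Proposition 8.18 and Theorem 8.58], [Mo2, Theorems 21.3.1–2] and [FFO, Theorems 1.3–1.4].

**(DH) $L^2$ existence** [DH, Corollary 3.7 of the arXiv version]. Let $\eta$ be a complete Kähler metric on $U$, and let $h_1$ be a smooth metric on $L|_U$. Suppose that $[c_1(L,h_1),\Lambda_\eta]$ is bounded below by a positive constant on forms of total degree $i$. Put $\bar\partial_\theta=\bar\partial+\theta$. Then every $\bar\partial_\theta$-closed $L^2$ form of degree $i$ with values in $E\otimes L$ is $\bar\partial_\theta$ of an $L^2$ form.

Let $\mathcal E$ be $E_A$ or $E_{<A}$, and let $|\cdot|_0$ denote a smooth metric on $\mathcal E\otimes L$ over $X$. Call a metric $h_1$ on $L|_U$ *adapted to $\mathcal E$* if, for some $\varepsilon>0$,
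$$\rho^{1-\varepsilon}|\cdot|_0\lesssim|\cdot|_{h\otimes h_1}\lesssim\rho^{\varepsilon}|\cdot|_0.\tag{8}$$

**Proposition 5.** *Let $\eta$ be a Kähler metric on $U$ of finite volume, with $\eta\ge\omega_P$ for some Poincaré metric $\omega_P$. Let $h_1$ be adapted to $\mathcal E$. Suppose that for some $t>0$,*
$$t\,c_1(L,h_1)=\eta-\chi,\qquad\chi\ge0,\qquad\operatorname{tr}_\eta\chi\le c.$$
*Then $\mathbb H^i(X,\operatorname{Dol}(\mathcal E)\otimes L)=0$ for $i>n+c$.*

*Proof.* The hypercohomology is computed by the total complex of smooth $(0,q)$-forms on $X$ with values in $\Omega_X^p(\log D)\otimes\mathcal E\otimes L$, with differential $\bar\partial_\theta$. Its inclusion in the corresponding complex of currents is a quasi-isomorphism. So it suffices to show that a smooth closed element $f$ of degree $i$ is exact as a current.

On $U$, regard $f$ as an $i$-form with values in $E\otimes L$. Logarithmic forms have Poincaré norm at most a power of $1+|\log\rho|$. By (8) and $\eta\ge\omega_P$, the norm $|f|_{h\otimes h_1,\eta}$ is bounded. Since $\eta$ has finite volume, $f$ is $L^2$.

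Let $\lambda_1,\dots,\lambda_n\ge0$ be the eigenvalues of $\chi$ with respect to $\eta$. In a diagonalizing frame, $[\eta-\chi,\Lambda_\eta]$ acts on $dz_I\wedge d\bar z_J$ by
$$i-n-\Big(\sum_{j\in I}\lambda_j+\sum_{j\in J}\lambda_j-\sum_{j=1}^n\lambda_j\Big)\ge i-n-c>0.$$
The metric $\eta$ is complete. So (DH) gives an $L^2$ form $g$ with $\bar\partial_\theta g=f$ on $U$.

Extend $|\cdot|_0$ to a smooth norm on $(0,q)$-forms on $X$ with values in $\Omega^p_X(\log D)\otimes\mathcal E\otimes L$. We claim that for every $E\otimes L$-valued form $v$ on $U$,
$$|v|_0\,\omega^n\ \lesssim\ |v|_{h\otimes h_1,\omega_P}\,\omega_P^n\ \le\ |v|_{h\otimes h_1,\eta}\,\eta^n.\tag{9}$$
For the first inequality, use $|dz_j/z_j|_{\omega_P}\gtrsim1$ and $|d\bar z_j|_{\omega_P}\gtrsim|z_j|$ for the variables defining $D$. With (8), these give $|v|_{h\otimes h_1,\omega_P}\gtrsim\rho^{2-\varepsilon}|v|_0$. Also $\omega_P^n\gtrsim\rho^{\varepsilon-2}\omega^n$.

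For the second inequality, let $\kappa_j\ge1$ be the eigenvalues of $\eta$ with respect to $\omega_P$. Passing from $\omega_P$ to $\eta$ divides the norm of $dz_I\wedge d\bar z_J$ by $(\prod_I\kappa_j\prod_J\kappa_j)^{1/2}\le\prod_{j=1}^n\kappa_j$. It multiplies the volume form by $\prod_{j=1}^n\kappa_j$. This proves (9).

By Cauchy–Schwarz and finiteness of the volume, $\int|g|_{h\otimes h_1,\eta}\,\eta^n<\infty$. By (9), $g$ has $L^1$ coefficients on $X$.

By completeness, there are compactly supported cutoffs $0\le\zeta_m\le1$ on $U$ with $\zeta_m\to1$ and $|d\zeta_m|_\eta\le1/m$. As currents on $X$,
$$\bar\partial_\theta(\zeta_mg)=\zeta_mf+\bar\partial\zeta_m\wedge g.$$
The last term tends to $0$ in $L^1$, again by (9). Since $\theta$ is a holomorphic bundle map on $X$, the operator $\bar\partial_\theta$ is continuous on currents. Hence $\bar\partial_\theta g=f$ on $X$. ∎

## 6. Choosing the metrics

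Fix a smooth metric $h_L$ on $L$, and put $h_A=h_L\prod|s_j|^{2a_j}$. Its curvature on $U$ is the restriction of a smooth form $\alpha_0\in\alpha$.

Up to factors $\rho^{\pm\delta}$, the generators in (7) have $h\otimes h_A$-norm $\prod|z_j|^{x_j}$. The exponents $x_j$ lie in $[0,1)$ for $E_A$ and in $(0,1]$ for $E_{<A}$. By compactness, there is $\varepsilon_0>0$ such that for all $\delta>0$,
$$\rho^{1-\varepsilon_0}|\cdot|_0\lesssim|\cdot|_{h\otimes h_A}\lesssim\rho^{-\delta}|\cdot|_0\quad\text{on }E_A\otimes L,\tag{10}$$
$$\rho^{1+\delta}|\cdot|_0\lesssim|\cdot|_{h\otimes h_A}\lesssim\rho^{\varepsilon_0}|\cdot|_0\quad\text{on }E_{<A}\otimes L.\tag{11}$$

### Proof of Theorem 1(i)

Put $k=k(\alpha)$. Theorem 2 gives a Kähler form $\eta_0=t\alpha_0+\omega+dd^cu$ on $X$ with $\operatorname{tr}_{\eta_0}\omega<k+\frac12$. Choose $\sigma>0$ with $(1+\sigma)(k+\frac12)<k+1$. For small $b,\delta_0>0$, put
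$$\psi_P=-b\log\rho^2-\delta_0\sum\log(-\log|s_j|^2).$$
Then $\omega_P=\omega+dd^c\psi_P$ is a Poincaré metric. Set
$$\eta=\eta_0+\sigma\omega_P,\qquad h_1=h_Ae^{-(u+\sigma\psi_P)/t}.$$
The metric $\eta$ is again a Poincaré metric, and $t\,c_1(L,h_1)=\eta-(1+\sigma)\omega$.

Passing from $h_A$ to $h_1$ multiplies norms by $\rho^{\sigma b/t}$, up to logarithmic factors. By (10), $h_1$ is adapted to $E_A$ once $\sigma b/t<\varepsilon_0$. Proposition 5 applies with $c=(1+\sigma)(k+\frac12)<k+1$. ∎

### Vanishing on a modification

Write $\mathcal K(X,D)=\operatorname{Dol}(E_{<A})\otimes L$.

Let $f:(X',D')\to(X,D)$ be a holomorphic map of snc pairs with $f^{-1}(D)\subset D'$. Each $f^*z_j$ is locally a unit times a monomial. Hence $f^*E$ is a tame harmonic bundle on $X'\setminus D'$, and (SM) holds for it with the frames $f^*e_l$ and divisors $f^*B_l$. We write $\mathcal K(X',D')$ for the complex formed from $f^*E$, $f^*A$ and $f^*L$.

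An *admissible blow-up* of $(X,D)$ is the blow-up $\mu:X'\to X$ of a connected closed submanifold $\Sigma\ne X$ having simple normal crossings with $D$. We equip it with the reduced divisor $D'=\mu^{-1}(D\cup\Sigma)$. We allow $\Sigma$ to be a divisor, in which case $\mu$ is the identity.

**Proposition 6.** *There is a finite composition of admissible blow-ups $\mu:(X',D')\to(X,D)$ such that $\mathbb H^i(X',\mathcal K(X',D'))=0$ for $i>2n-\nu(\alpha)$.*

*Proof.* We may assume $n\geq1$. Put $c=n-\nu(\alpha)+\frac12$, and choose $\sigma>0$ with $(1+2\sigma)c<n-\nu(\alpha)+1$. By formula (1) and Proposition 4, there are $t_0$, $Y$ and $u$ such that
$$\eta_0=t_0\alpha_0+\omega+dd^cu>0,\qquad\operatorname{tr}_{\eta_0}\omega<c\quad\text{on }X\setminus Y.$$
By Hironaka's principalization theorem [BM, Wł], there is a composition of admissible blow-ups with $\mu^{-1}(Y)\subset D'$.

We work on $U'=X'\setminus D'$ and omit pullbacks from the notation. Now $\rho$, $s_j$ and $\varepsilon_0$ refer to $(X',D')$. The bounds in Proposition 4 and the Nullstellensatz give $N\log\rho-C\le u\le C$ for some $N$.

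Apply (2), including all components of $D'$ in the sum. For small $\delta_0>0$, put $\psi_P=\psi-\delta_0\sum\log(-\log|s_j|^2)$. Then $\omega_P=\omega+dd^c\psi_P$ is a Poincaré metric on $U'$. There are constants $0<b\le b'$ with
$$b'\log\rho-C\le u+\sigma\psi_P\le b\log\rho+C.\tag{12}$$

With all these data fixed, choose $t>t_0$ so large that $b'/(2t)<\varepsilon_0$. Since $\alpha$ is nef, there is $w\in C^\infty(X)$ with
$$\eta_1=(t-t_0)\alpha_0+\sigma\omega+dd^cw>0.$$
Because $w$ is smooth, increasing $t$ has introduced no new singularities. Set
$$\Phi=u+\sigma\psi_P+w,\qquad h_1=h_Ae^{-\Phi/t},$$
$$\eta=\eta_0+\sigma\omega_P+\eta_1=t\alpha_0+(1+2\sigma)\omega+dd^c\Phi.$$
Then $\eta\ge\sigma\omega_P$, $\operatorname{tr}_\eta\omega<c$, and $t\,c_1(L,h_1)=\eta-(1+2\sigma)\omega$.

By (11) and (12),
$$\rho^{1+\delta-b/(2t)}|\cdot|_0\lesssim|\cdot|_{h\otimes h_1}\lesssim\rho^{\varepsilon_0-b'/(2t)}|\cdot|_0.$$
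Taking $\delta<b/(2t)$ shows that $h_1$ is adapted.

It remains to check that $\eta$ has finite volume. Choose a Kähler form $\omega''\ge t\alpha_0+(1+2\sigma)\omega$ on $X'$. By (12), $\Phi\to-\infty$ along $D'$. So $\Phi_m=\widetilde\max(\Phi,-m)$ is smooth and $\omega''$-plurisubharmonic on $X'$. It equals $\Phi$ on any open set $W\Subset U'$ once $m$ is large. Hence
$$\int_W\eta^n\le\int_{X'}(\omega''+dd^c\Phi_m)^n=\int_{X'}(\omega'')^n.$$
Proposition 5 now gives vanishing for $i>n+(1+2\sigma)c$, and so for $i>2n-\nu(\alpha)$. ∎

## 7. Descent along blow-ups

**Lemma 7.** *Let $\mu:(X',D')\to(X,D)$ be an admissible blow-up with centre $\Sigma$. Every term of $\mathcal K(X',D')$ has vanishing higher direct images. If $\Sigma\subset D$, then $\mu_*\mathcal K(X',D')=\mathcal K(X,D)$. Otherwise there is an exact sequence of complexes*
$$0\to\mu_*\mathcal K(X',D')\to\mathcal K(X,D)\to\mathcal K(\Sigma,D|_\Sigma)\to0.$$

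*Proof.* Work near a point of $\Sigma$, in coordinates where $\Sigma$ is a coordinate subspace and $D$ is a union of coordinate hyperplanes. Among the coordinate hyperplanes containing $\Sigma$, suppose that $r$ belong to $D$ and $s$ do not. Put $F=\mu^{-1}(\Sigma)$.

By (7), the degree $p$ terms on $X$ and $X'$ are direct sums of corresponding sheaves
$$\Omega^p_X(\log D)(\lceil G\rceil-D)\quad\text{and}\quad\Omega^p_{X'}(\log D')(\lceil\mu^*G\rceil-D'),\qquad G=A-B_l.$$
The same description holds on $\Sigma$ if $r=0$. By the projection formula, we may assume that the coefficients of $G$ lie in $(0,1]$. The two sheaves then become $\Omega_X^p(\log D)$ and
$$\mathcal F_m=\Omega^p_{X'}(\log D')(mF).$$
Here $0\le m\le r-1$ if $r\ge1$, and $m=-1$ if $r=0$.

*Higher direct images.* We prove that $R^q\mu_*\mathcal F_m=0$ for $q>0$ and all $m\le r-1$, by induction on $s$. If $r+s=1$, then $\mu$ is the identity. If $s=0$, then $\Omega^p_{X'}(\log D')=\mu^*\Omega^p_X(\log D)$. The assertion is then the standard vanishing $R^q\mu_*\mathcal O(mF)=0$ for $m<\operatorname{codim}\Sigma$.

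Otherwise, choose a coordinate hyperplane $H\supset\Sigma$ not belonging to $D$. Its strict transform $H'=\mu^*H-F$ is the blow-up of $H$ along $\Sigma$. Restriction of forms gives
$$0\to\Omega^p_{X'}(\log(D'+H'))\big((m+1)F-\mu^*H\big)\to\mathcal F_m\to\Omega^p_{H'}(\log D'|_{H'})(mF)\to0.$$
The induction hypothesis applies to the left term with parameters $(r+1,s-1,m+1)$, and to the right term with $(r,s-1,m)$.

*Direct images.* We have $\mu_*\mathcal F_m\subset\Omega^p_X(\log D)$. This is immediate in codimension one and follows from Hartogs' theorem otherwise. If $r\ge1$, equality holds, because $m\geq0$ and logarithmic forms pull back to logarithmic forms.

If $r=0$, then $\mathcal F_{-1}$ consists of the sections of $\Omega^p_{X'}(\log\mu^*D)$ whose restriction to $F$, as forms, is zero. Since $F\to\Sigma$ is a surjective submersion, $\mu_*\mathcal F_{-1}$ is the kernel of the surjection $\Omega^p_X(\log D)\to\Omega^p_\Sigma(\log D|_\Sigma)$.

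The maps in the statement are induced by pullback of $E\otimes L$-valued forms. So they do not depend on the frame, and they commute with $\theta$. ∎

### Proof of Theorem 1(ii)

We use induction on $n$. The case $n=0$ is trivial. Let $i>d(\alpha,D)$, and let
$$(X_N,\Delta_N)\to\dots\to(X_0,\Delta_0)=(X,D)$$
be the sequence from Proposition 6, with centres $\Sigma_j\subset X_j$. Put $\mathcal K_j=\mathcal K(X_j,\Delta_j)$. Taking $Z=X$ shows that $d(\alpha,D)\ge2n-\nu(\alpha)$. Hence $\mathbb H^i(X_N,\mathcal K_N)=0$.

If $\Sigma_j\subset\Delta_j$, Lemma 7 gives $\mathbb H^i(X_{j+1},\mathcal K_{j+1})=\mathbb H^i(X_j,\mathcal K_j)$. Otherwise it gives an exact sequence
$$\mathbb H^i(X_{j+1},\mathcal K_{j+1})\to\mathbb H^i(X_j,\mathcal K_j)\to\mathbb H^i\big(\Sigma_j,\mathcal K(\Sigma_j,\Delta_j|_{\Sigma_j})\big).\tag{13}$$
Here $\Sigma_j$ is a compact Kähler manifold of dimension less than $n$. The map $f:\Sigma_j\to X$ embeds $\Sigma_j\setminus\Delta_j$ in $U$.

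Every subvariety $Z'\subset\Sigma_j$ not contained in $\Delta_j$ therefore maps bimeromorphically onto a subvariety $Z\not\subset D$. Some Kähler form on $\Sigma_j$ dominates $f^*\omega$, so $\nu(f^*\alpha|_{Z'})\ge\nu(\alpha|_Z)$. It follows that
$$d(f^*\alpha,\Delta_j|_{\Sigma_j})\le d(\alpha,D)<i.$$
By the induction hypothesis, the last group in (13) is zero. Descending from $j=N$ to $j=0$ proves the theorem. ∎

### Proof of Corollary 3

Take the trivial harmonic bundle. Then $\theta=0$, so every complex above is the direct sum of its terms. Fix $(p,q)$ and run the same induction for $H^q$ of the degree $p$ term. This group vanishes automatically on manifolds of dimension less than $\max(p,q)$. So only subvarieties of dimension at least $\max(p,q)$ enter. When $p=n$, the only such subvariety is $X$, and the condition reads $q>n-\nu(\alpha)$. ∎

## 8. Examples and sharpness

**The numerical hypothesis is strictly weaker.** Let $S=\mathbb P(V)$, where $V$ is the nonsplit extension of $\mathcal O$ by $\mathcal O$ on an elliptic curve. The class $\xi=c_1(\mathcal O_S(1))$ spans an extremal ray of the nef cone and contains no smooth semipositive form [DPS, Example 1.7]. It has $k(\xi)=1$.

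On $X=S^m$, let $L$ be the tensor product of the pullbacks of $\mathcal O_S(1)$. By Theorem 2(3), $k(c_1(L))\le m$. So Theorem 1 gives vanishing for $i>3m$, for every $D$ and every tame harmonic bundle.

The bundle $L$ is neither big nor semiample. If $L=L_1\otimes N$ with $L_1$ semipositive and $N$ nef, extremality forces the curvature of $L_1$ to vanish along each factor, and hence identically. The Deng–Hao theorem therefore gives only the trivial range $i>4m$.

**The bound in (ii) is attained by powers of every globally generated bundle.** Take $D=0$, $E$ trivial, and $L=f^*\mathcal O(1)$ for a holomorphic map $f:X\to\mathbb P^N$. Let $Z$ attain $d(c_1(L),0)$. Put $y=\dim f(Z)$ and $e=\dim Z-y$, so that $d(c_1(L),0)=y+2e$.

For $m>n$, choose $\tau\in H^0(\mathbb P^N,\Omega^y(m))$ that is nonzero on $f(Z)_{\rm reg}$. Pull $f^*\tau\wedge\omega^e$ back to a resolution of $Z$, and integrate along the fibres over a dense open subset of $f(Z)$. The result is a positive multiple of $\tau$. A $\bar\partial$-exact form of this type would give zero, by bidegree. Hence $H^e(X,\Omega_X^{y+e}\otimes L^m)\ne0$.

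**The bound in (i) is sharp and cannot be replaced by the bound in (ii).** Let $X$ be the blow-up of a point of $\mathbb P^n$, with $n\ge2$. Let $D$ be the exceptional divisor, $L$ the pullback of $\mathcal O(1)$, $E$ trivial and $A=0$. Then $k(\alpha)=n-1$ and $d(\alpha,D)=n$. The residue sequence gives
$$H^{n-1}(X,K_X(D)\otimes L)\simeq H^{n-1}(D,K_D)=\mathbb C.$$
So $\mathbb H^{n+k(\alpha)}(X,\operatorname{Dol}(E_0)\otimes L)\neq0$.
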